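\documentclass[a4paper, 11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{Khovanov homology over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no refinement of Khovanov homology to spectra is a homotopy
coherent functor on oriented links and cobordisms in $S^3$, and that no such
functor on links in $\R^3$ is local. The obstruction is the Hopf element
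$\eta$, and it does not depend on how the refinement is constructed.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Khovanov Spectra and Higher Functoriality}
Khovanov homology [K1] is functorial under link cobordisms in
$\R^3\times[0,1]$. This was proved up to sign in [J1], [K2] and [BN], and
the sign was removed in [CMW]. Morrison, Walker and Wedrich [MWW] extended
the functor to $S^3\times[0,1]$ and used it to define invariants of
$4$-manifolds, the skein lasagna modules.

Lipshitz and Sarkar [LS1], and Hu, Kriz and Kriz [HKK], refined the homology
groups to spectra. Lawson, Lipshitz and Sarkar [LLS] proved that these
spectra are functorial in $\R^3\times[0,1]$ up to homotopy and sign. In
[LS2], Lipshitz and Sarkar raised the problem of going further, to an
$(\infty,1)$-functor from links and cobordisms to spectra, so that a family
of cobordisms induces a family of maps.

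A four-dimensional field theory would need two more properties from such a
functor. It should be defined for links in $S^3$, as in [MWW]. It should
also be local, as is any invariant that comes from a braided monoidal
$(\infty,2)$-category. Categories of this kind have been built from Soergel
bimodules, over the rationals in [LMRSW] and over complex oriented ring
spectra in [Li].

\subsection{The Results of This Note}
We prove that over the sphere spectrum neither property can be achieved. A
\emph{lift} of Khovanov homology over a ring spectrum $R$ is an
$(\infty,1)$-functor to $R$-modules with the expected values on unlinks. It
is \emph{local} if it depends linearly on a small split sublink, while the
sublink moves around another component. Precise definitions are in Section
\ref{prel}. Let $\eta\in\pi_1R$ be the image of the Hopf element.

\begin{theorem}
Suppose that $\eta$ is not divisible by $2$ in $\pi_1R$. Then
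\begin{itemize}
\item[(a)] Khovanov homology has no local lift over $R$ for links in $\R^3$;
\item[(b)] Khovanov homology has no lift over $R$ for links in $S^3$.
\end{itemize}
\end{theorem}

We do not assume that a lift has any relation to the spectra of [LS1] and
[HKK], nor that it has skein triangles. By (b), skein lasagna modules have
no refinement to spectra on which cobordisms in a collar of the boundary
act coherently and whose value on the $4$-ball lifts Khovanov homology.

The method comes from Jacobsson's disproof of functoriality over $\Z[c]$
[J2]. He evaluates a geometrically trivial movie on the unlink of two
components, where there is no differential, and the outcome forces the
extra coefficient $c$ to vanish. We do this one dimension higher, with
$\eta$ in the place of $c$. The trivial movie becomes a null-homologous
loop of unknotted tori. We evaluate its essential part by cutting the tori
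along the two-component unlink.

For the particular planar theory of [HKK] it is known that a loop of
cobordisms can have nontrivial monodromy; see [LLS], Section 2.3.
Proposition \ref{half} shows that such monodromy is present in every lift.
The quarter turn of the unknotted torus in Section \ref{quarter} is one of
the extendable diffeomorphisms of Montesinos [Mo]. A precedent for (b) is
the theorem of Migdail and Wehrli [MW] that odd Khovanov homology is not
functorial in $S^3\times[0,1]$.

Two possibilities are not excluded by the theorem. There may be a non-local
lift for links in $\R^3$. There may also be twisted theories, in which
surfaces carry tangential framings, or in which the maps are defined only
up to units of $R$.

\subsection{A Remark on Coefficients}
Throughout, $R$ is an associative ($E_1$) ring spectrum. The hypothesis of
the theorem holds for the sphere spectrum, and also for $ko$, $KO$, $tmf$,
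$MSpin$ and $MSU$, since in each case $\eta$ generates $\pi_1R=\Z/2$. It
fails for ordinary rings and for complex oriented ring spectra, where
$\eta=0$.

\subsection{Outline}
In Section \ref{prel} we define lifts, locality, and the monodromy of a
loop of tori. In Section \ref{proof} we find a relation between three such
loops and deduce the theorem from it.

\tableofcontents

\section{Preliminaries}
\label{prel}
\subsection{Khovanov Homology of Unlinks}
A \emph{state} of a diagram without crossings is a labelling of its circles
by $\boldsymbol{1}$ or $X$. Its degree is the number of labels
$\boldsymbol{1}$ minus the number of labels $X$. The states form a basis of
the Khovanov homology of the diagram, and Morse modifications act as
follows.
\begin{itemize}
\item A birth labels the new circle by $\boldsymbol{1}$.
\item A death sends $X$ to $1$ and $\boldsymbol{1}$ to $0$.
\item A merge is the multiplication of $\Z[X]/(X^2)$.
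\item A split sends $\boldsymbol{1}$ to
$\boldsymbol{1}\otimes X+X\otimes\boldsymbol{1}$, and $X$ to $X\otimes X$.
\end{itemize}
Each of these changes the degree by the Euler characteristic of the
cobordism.

\subsection{Lifts}
\label{lifts}
Let $Y$ be $\R^3$ or $S^3=\R^3\cup\{\infty\}$. The objects of the
$\infty$-category $\mathcal{L}(Y)$ are pairs $(L,j)$, where $L\subset Y$ is
an oriented link and $j\in\Z$. The space of morphisms from $(L,j)$ to
$(L',j')$ is the space, with the $C^\infty$ topology, of oriented
cobordisms in $Y\times[0,1]$ from $L$ to $L'$ which are cylindrical near
the ends and have Euler characteristic $j'-j$.

\begin{definition}
A \emph{lift} of Khovanov homology over $R$, for links in $Y$, is a functor
of $\infty$-categories $F\colon\mathcal{L}(Y)\to\Mod_R$ with two properties.
\begin{itemize}
\item If $D\subset\R^2$ is a diagram without crossings, then $F(D,j)$ is a
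free $R$-module with a basis indexed by the states of degree $j$.
\item In these bases, a Morse modification between two such diagrams acts
by Khovanov's matrix, up to the signs of the entries.
\end{itemize}
\end{definition}

\begin{remark}
The freedom of signs accommodates the various sign conventions. A functor
to bounded below spectra whose integral homology is Khovanov's functor, up
to sign, is a lift over the sphere spectrum. Indeed, a bounded below
spectrum with free homology concentrated in degree $0$ is a wedge of
spheres, and maps between such wedges are determined by homology.
\end{remark}

We use $F$ through its effect on families. A family of objects over a space
$P$ is sent to a local system of $R$-modules on $P$, that is, a functor from
the fundamental $\infty$-groupoid of $P$ to $\Mod_R$. (Parallel transport is
induced by traces of isotopies.) A family of cobordisms is sent to a map of
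local systems. This is compatible with composition, pullback and homotopy
of families. We write $R$ also for the constant local system.

Homotopy classes of maps between two local systems form an abelian group,
and composition is biadditive. Call a map \emph{even} if its class is
divisible by $2$. A composition with an even factor is even.

The standard punctured torus from $\emptyset$ to a circle consists of a
birth, a split and a merge. It sends $1$ to $(\pm1\pm1)X$, so it induces an
even map. So does the standard punctured torus from a circle to
$\emptyset$.

\subsection{Locality}
\label{locality}
Let $O\subset\R^3$ be an unknot which contains a straight segment, and let
$\mu$ be a round meridian of this segment. For a link $L$ and a point
$x\in\mu$, let $L_x$ be a copy of $L$ shrunk into a small ball and
translated so that the ball has centre $x$. The same can be done with
cobordisms.

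\begin{definition}
A lift $F$ for links in $\R^3$ is \emph{local} if there are a stable
$\infty$-category $\mathcal{C}$, a functor
$Z\colon\mathcal{L}(\R^3)\to\mathcal{C}$, and a local system of exact
functors $K_x\colon\mathcal{C}\to\Mod_R$ over $\mu$, such that
\begin{displaymath}
\begin{split}
F(L,j)&\simeq\hom_{\mathcal{C}}\bigl(Z(\emptyset,0),Z(L,j)\bigr),\\
F(O\cup L_x,j+1)&\simeq K_xZ(L,j),
\end{split}
\end{displaymath}
naturally in $(L,j)$. The first is an equivalence of spectra, and the
second an equivalence of local systems of $R$-modules over $\mu$.
\end{definition}

This condition is weak. It follows from either of the usual meanings of
locality.

\begin{example}
Suppose that $F$ has a K\"unneth formula
$F(O\cup L_x)\simeq M_x\otimes_RF(L)$ of graded modules, natural in $L$ and
continuous in $x$. Then $F$ is local, with $\mathcal{C}$ the category of
graded $R$-modules and $K_x$ a graded piece of $M_x\otimes_R(-)$.
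\end{example}

\begin{example}
Suppose that $F$ is obtained, by the first formula of the definition, from
a braided monoidal functor $Z$ on the $(\infty,2)$-category of oriented
tangles. Suppose that the target has stable morphism categories, with exact
composition and tensor product. Let $\mathcal{C}$ be the endomorphism
category of the unit object. Placing an object of $\mathcal{C}$ beside a
strand and closing up the strand is an exact functor. The double braiding
of the unit object with the strand is an automorphism of this functor. It
defines the local system $K_x$, so $F$ is local.
\end{example}

\subsection{Loops of Tori}
Let $\mathcal{T}(Y)$ be the space of unknotted oriented tori in
$Y\times\R$. It is homotopy equivalent to a component of the endomorphism
space of $(\emptyset,0)$. Since $F(\emptyset,0)=R$, a lift $F$ sends a loop
in $\mathcal{T}(Y)$ to an endomorphism of the constant local system on the
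circle, that is, to an element of
\begin{displaymath}
R^0(S^1)=\pi_0R\oplus\pi_1R.
\end{displaymath}
We call the second component the \emph{monodromy} of the loop. It defines a
homomorphism
\begin{displaymath}
\phi\colon H_1(\mathcal{T}(Y);\Z)\longrightarrow\pi_1R.
\end{displaymath}
If a loop induces an even map, then its monodromy lies in $2\pi_1R$.

\begin{proposition}
\label{full}
Let $n_\theta$ be the rotation of $Y$ through the angle $\theta$ about a
line in $\R^3$ or a great circle in $S^3$. For every
$\Sigma\in\mathcal{T}(Y)$, the loop $n_\theta\Sigma$, $0\le\theta\le2\pi$,
is null-homotopic.
\end{proposition}

\begin{proof}
Isotope $\Sigma$ to a torus of revolution about the axis, lying in one
level of $Y\times\R$. Applying $n_\theta$ to the isotopy gives a homotopy
to a constant loop.
\end{proof}

We need one classical fact about the transfer. Let
$p\colon\widetilde P\to P$ be a double cover. The left and right adjoints
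$p_!$ and $p_*$ of the pullback of local systems agree: both take the sum
over the two points of a fibre. Composing a unit and a counit, we get
\begin{equation}
\label{transfer}
R\longrightarrow p_*R\simeq p_!R\longrightarrow R .
\end{equation}
This element of $R^0(P)$ is the transfer of $1$. It is represented by
$P\to B\Sigma_2\to\Omega^\infty S^\infty\to\Omega^\infty R$, where the
middle map is that of Barratt and Priddy, and this map sends the
transposition to $\eta$; see [BP] and [KP]. Thus \emph{for the connected
double cover of the circle, the component of \eqref{transfer} in $\pi_1R$
is $\eta$.}

\section{An Obstruction to Higher Functoriality}
\label{proof}
Fix a lift $F$ for links in $\R^3$. A lift for links in $S^3$ gives one by
restriction.

\subsection{The Half Turn}
Identify $\R^3\times\R$ with $\mathbb{C}^2$, using $(\im z,w)$ as space
coordinates and $\re z$ as time. Consider the torus
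\begin{displaymath}
T=\{|z|=|w|=1/\sqrt2\}.
\end{displaymath}
The rotation of $\R^3$ through the angle $\pi$ about the $\re w$-axis acts
by $(z,w)\mapsto(\bar z,\bar w)$. It preserves $T$ and its orientation. So
the rotations about this axis through angles from $0$ to $\pi$ carry $T$
around a loop $f$ in $\mathcal{T}(\R^3)$. We call $f$ the \emph{half turn}.

\begin{proposition}
\label{half}
For every lift, $\phi(f)=\eta$.
\end{proposition}

\begin{proof}
The level $\re z=0$ meets $T$ in an unlink $U=C\cup C'$ of two coaxial
circles. After inserting a collar at this level, we have a movie
\begin{displaymath}
\emptyset\xrightarrow{\ N_-\ }U\xrightarrow{\ N_+\ }\emptyset
\end{displaymath}
of two annuli. Up to isotopy, $N_-$ is a birth followed by a split, and
$N_+$ is a merge followed by a death. Let $N\colon U\to C$ be the
rotationally symmetric cobordism in which $C$ stays fixed while $C'$ shrinks
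in its plane and dies.

The subgroup $O(2)\subset SO(3)$ which preserves the common axis of the
circles preserves $U$ and $N_\pm$, with their orientations. Its subgroup
$SO(2)$ also preserves $C$ and $N$, and its other elements exchange $C$ and
$C'$. Applying all rotations, we therefore turn $U$ and $N_\pm$ into
families over $SO(3)/O(2)=\RP^2$, and $C$ and $N$ into families over
$SO(3)/SO(2)=S^2$. The loop $f$ is the restriction of $N_+\circ N_-$ to a
projective line $\RP^1$.

Let $p\colon S^2\to\RP^2$ be the covering map. We obtain a local system
$E=F(U,0)$ on $\RP^2$, a local system $\ell=F(C,1)$ on $S^2$, and maps
\begin{displaymath}
a=F(N_-)\colon R\to E,\qquad b=F(N_+)\colon E\to R,\qquad
e=F(N)\colon p^*E\to\ell .
\end{displaymath}
A fibre of $E$ has the basis $\boldsymbol{1}\otimes X$,
$X\otimes\boldsymbol{1}$, with the label of $C$ written first, and a fibre
of $\ell$ has the basis $\boldsymbol{1}$. On fibres we have
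\begin{displaymath}
\begin{split}
a(1)&=\pm\,\boldsymbol{1}\otimes X\pm X\otimes\boldsymbol{1},\\
b(\boldsymbol{1}\otimes X)&=\pm1,\qquad b(X\otimes\boldsymbol{1})=\pm1,\\
e(\boldsymbol{1}\otimes X)&=\pm\boldsymbol{1},\qquad
e(X\otimes\boldsymbol{1})=0.
\end{split}
\end{displaymath}
At the antipodal point of $S^2$ the two circles exchange their roles.
Hence the adjoint $E\to p_*\ell$ of $e$ is an equivalence on every fibre,
and so an equivalence of local systems. The same holds for
$e\circ p^*a\colon R\to\ell$. Use these equivalences to identify $\ell$
with $R$ and $E$ with $p_*R$. Then $a$ is adjoint to the identity, so it is
the unit $R\to p_*R$.

The map $b\colon p_!R\to R$ is adjoint to an endomorphism of the constant
local system on $S^2$, that is, to a map $u\colon S^2\to\Omega^\infty R$.
By the formulas above, $u$ takes values in the component of $1$ or of $-1$.
The preimage of $\RP^1$ is a great circle. It bounds a disc in $S^2$, so
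the restriction of $u$ to it is homotopic to the constant $\pm1$. Hence
over $\RP^1$ the map $b$ is the counit up to sign, and $b\circ a$ is, up to
sign, the transfer \eqref{transfer} for the connected double cover of the
circle. Thus $\phi(f)=\pm\eta=\eta$.
\end{proof}

\subsection{The Quarter Turn}
\label{quarter}
Let $O$ be an unknot, and let $B$ be a ball which meets $O$ in a diameter.
Let $H$ be the cylinder $O\times[0,1]$ with a trivial handle attached
inside $B\times[0,1]$. Let $H_\theta$ be the result of rotating the part of
$H$ in $B\times[0,1]$ through the angle $\theta$ about the diameter. This
is the analogue for a handle of Gramain's loop of knots [G]. Closing up
with standard discs $D_\pm$, we get a loop $\gamma$ in $\mathcal{T}(\R^3)$:
\begin{equation}
\tag{$*$}
\emptyset\xrightarrow{\ D_-\ }O\xrightarrow{\ H_\theta\ }O
\xrightarrow{\ D_+\ }\emptyset,\qquad 0\le\theta\le2\pi .
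\end{equation}

Both $f$ and $\gamma$ preserve the time coordinate. We now show that their
sum is twice a loop which does not.

\begin{proposition}
\label{relation}
There is a loop $\delta$ such that $f+\gamma-2\delta=0$ in
$H_1(\mathcal{T}(\R^3);\Z)$.
\end{proposition}

\begin{proof}
Regard $T$ as lying in the unit sphere $S^4\subset\mathbb{C}^2\times\R$,
with last coordinate $s=0$. The isometry
\begin{displaymath}
g(z,w,s)=(\bar w,z,-s)
\end{displaymath}
preserves $T$ and its orientation, and fixes the point $o=(1,1,0)/\sqrt2$
of $T$. The orthogonal complement of $o$ in $\R^5$ is the sum of the real
planes
\begin{displaymath}
P_1=\langle(i,0,0),(0,i,0)\rangle,\qquad
P_2=\langle(1,-1,0),(0,0,1)\rangle,
\end{displaymath}
which are the tangent and normal planes of $T$ at $o$. Let
$\rho(\alpha,\beta)$ fix $o$, rotate $P_1$ through $\alpha$, and rotate
$P_2$ through $\beta$. Then
\begin{displaymath}
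g=\rho(\pi/2,\pi).
\end{displaymath}
Let $S_k$ be the great $2$-sphere $S^4\cap(\R o\oplus P_k)$, for $k=1,2$.
The torus $T$ is tangent to $S_1$ at $o$, and it meets $S_2$ in the four
points $(\pm1,\pm1,0)/\sqrt2$.

Near $o$, the torus is the graph of a $g$-equivariant function from $P_1$
to $P_2$ which vanishes to first order at the origin. Multiplying the
function by a radial cut-off, we deform $T$ to a torus $T'$ which coincides
with $S_1$ near $o$. All tori in this deformation are $g$-invariant and meet
$S_2$ in the same four points.

Stereographic projection from $o$ identifies $S^4\setminus\{o\}$ with
$P_1\oplus P_2$, on which $\rho$ acts linearly. There $T'$ coincides with
the plane $P_1$ outside a compact set. Since $T'$ is unknotted, a compactly
supported isotopy takes it to $P_1$ with a trivial handle. (An isotopy in
$S^4$ can be made to preserve $o$ and the tangent plane at $o$. Its
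derivative there can then be corrected by rotations $\rho$, and the isotopy
made stationary near $o$.) Enclose the support of this isotopy and the
handle in a product $W$ of an interval in $P_1$ and a round $3$-ball
orthogonal to it, both centred at the origin.

Choose a point $q\in S_2\setminus T$ so close to $o$ that it lies outside a
$\rho$-invariant ball containing $W$. Then every torus
$\rho(\alpha,\beta)T'$ lies in $S^4\setminus\{q\}\cong\R^4$. The resulting
map $\R^2\to\mathcal{T}(\R^3)$ is periodic under the lattice generated by
$(\pi/2,\pi)$ and $(0,2\pi)$. Hence we get a homomorphism from this lattice
to $H_1(\mathcal{T}(\R^3);\Z)$. Let $\delta$ be the image of $(\pi/2,\pi)$.
Since
\begin{displaymath}
(\pi,0)+(0,2\pi)=2\,(\pi/2,\pi),
\end{displaymath}
it remains to identify the images of $(\pi,0)$ and $(0,2\pi)$.

The first is the loop $\rho(\alpha,0)T'$, $0\le\alpha\le\pi$. The rotations
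$\rho(\alpha,0)$ fix $S_2$ pointwise. So we may deform $T'$ back to $T$, and
then move $q$ within the connected set $S_2\setminus T$ to the pole
$(0,0,1)$, without the tori ever meeting $q$. Stereographic projection from
the pole fixes $T\subset\mathbb{C}^2$, and turns $\rho(\alpha,0)$ into the
rotation of the $(\im z,\im w)$-plane. The loop has become $f$.

The second is the loop $\rho(0,\beta)T'$, $0\le\beta\le2\pi$. Outside $W$
these tori coincide with $S_1$, and inside $W$ the handle rotates about
$S_1$. Now $S_1$ is an unknotted sphere in $S^4\setminus\{q\}$, and $W$ is
a standard ball meeting it in a disc. So an isotopy of $\R^4$ takes $S_1$
to $D_+\circ(O\times[0,1])\circ D_-$ and $W$ to $B\times[0,1]$, respecting
the rotations. The loop becomes $\gamma$ or its inverse. In the latter case
we add $\gamma$ to $\delta$.
\end{proof}

Propositions \ref{half} and \ref{relation} determine the monodromy of the
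movie $(*)$ modulo $2$.

\begin{proposition}
\label{handle}
For every lift, $\phi(\gamma)\equiv\eta$ modulo $2\pi_1R$. \qed
\end{proposition}

\subsection{Proof of the Theorem}
By Proposition \ref{handle}, it is enough to show in both cases that
$\phi(\gamma)\in2\pi_1R$.

\subsubsection{Local Lifts}
Suppose that $F$ is local. Take the diameter of $B$ on the straight segment
of $O$. Present the handle by creating a standard punctured torus $\Pi$ in
a small ball with centre $x\in\mu\subset B$, and then merging its boundary
circle $C$ with $O$. Choose $C$ round, with its axis through $x$ and
parallel to the diameter of $B$.

Rotation about the diameter moves the centre of the small ball to a point
$x(\theta)\in\mu$, and turns its contents about the axis of $C$. Thus
$H_\theta$ is a composition
\begin{displaymath}
(O,1)\xrightarrow{\ (O\times[0,1])\,\cup\,(\Pi_\theta)_{x(\theta)}\ }
(O\cup C_{x(\theta)},0)\longrightarrow(O,-1),
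\end{displaymath}
where $\Pi_\theta\colon\emptyset\to C$ is $\Pi$ rotated through $\theta$
about the axis of $C$.

Cap off $C$ with a rotationally symmetric disc. The loop $\Pi_\theta$
becomes a full turn of an unknotted torus, which is null-homotopic by
Proposition \ref{full}. The disc induces an equivalence $F(C,-1)\to R$.
Hence the loop $F(\Pi_\theta)$ is homotopic to the constant loop at
$F(\Pi)$, which is even by Section \ref{lifts}.

By the first formula in the definition of locality, the loop
$Z(\Pi_\theta)$ is therefore homotopic to a constant loop at $2y$, for some
morphism $y\colon Z(\emptyset,0)\to Z(C,-1)$. By the second formula, the
first arrow above induces the map of local systems
\begin{displaymath}
K_{x(\theta)}Z(\Pi_\theta)\simeq K_{x(\theta)}(2y)\simeq
2\,K_{x(\theta)}(y),
\end{displaymath}
where the last step uses exactness. This map is even. So the movie $(*)$
induces an even map, and $\phi(\gamma)\in2\pi_1R$. This proves (a).

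\subsubsection{Lifts for Links in $S^3$}
Suppose that $F$ is defined on $\mathcal{L}(S^3)$. Take $O$ to be a great
circle and $B$ a round ball centred on it, both away from $\infty$. Let
$n_\theta$ be the rotation of $S^3$ about $O$, so that
$H_\theta=n_\theta H$. By Proposition \ref{full}, the loop
\begin{displaymath}
n_\theta(D_+\circ H\circ D_-)=n_\theta D_+\circ H_\theta\circ n_\theta D_-
\end{displaymath}
is null-homotopic in $\mathcal{T}(S^3)$. Each of its three factors is a
loop of cobordisms with fixed boundary, so we may run them one after
another. This gives
\begin{displaymath}
0=\phi(n_\theta D_+\circ H\circ D_-)+\phi(\gamma)
+\phi(D_+\circ H\circ n_\theta D_-).
\end{displaymath}
The first loop has the constant factor $H\circ D_-$, and the last has the
constant factor $D_+\circ H$. These are standard punctured tori, which
induce even maps. So the first and last terms lie in $2\pi_1R$, and hence
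so does $\phi(\gamma)$. This proves (b). \qed

\begin{remark}
Part (b) also holds for normally framed links and cobordisms, which is the
setting of [MWW]. The tori whose framing is homotopic to the Seifert framing
form, up to homotopy, a circle bundle over $\mathcal{T}(S^3)$. Its fibre is
the loop $\nu$ which rotates the framing. In the proof of Proposition
\ref{half}, give $T$ the radial framing, extend it symmetrically over $N$,
and let all framings rotate. We get families over $\RP^2\times S^1$ and
$S^2\times S^1$, and a map $u\colon S^2\times S^1\to\Omega^\infty R$. The
loop $\nu$ is covered by two homotopic circles in $S^2\times S^1$, and
$\phi(\nu)$ is the sum of the classes of $u$ on them. Hence
$\phi(\nu)\in2\pi_1R$, and $\phi$ modulo $2$ descends to
$H_1(\mathcal{T}(S^3);\Z)$. The proof of (b) now applies unchanged, since
the framing of $O$ extends over the discs $n_\theta D_\pm$ uniquely up to
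contractible choice.
\end{remark}

\begin{thebibliography}{LMRSW}

\bibitem[BN]{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. 9 (2005), 1443--1499.

\bibitem[BP]{BP} M. Barratt and S. Priddy, \emph{On the homology of
non-connected monoids and their associated groups}, Comment. Math. Helv. 47
(1972), 1--14.

\bibitem[CMW]{CMW} D. Clark, S. Morrison and K. Walker, \emph{Fixing the
functoriality of Khovanov homology}, Geom. Topol. 13 (2009), 1499--1582.

\bibitem[G]{G} A. Gramain, \emph{Sur le groupe fondamental de l'espace des
n\oe uds}, Ann. Inst. Fourier 27 (1977), no. 3, 29--44.

\bibitem[HKK]{HKK} P. Hu, D. Kriz and I. Kriz, \emph{Field theories, stable
homotopy theory, and Khovanov homology}, Topology Proc. 48 (2016), 327--360.

\bibitem[J1]{J1} M. Jacobsson, \emph{An invariant of link cobordisms from
Khovanov homology}, Algebr. Geom. Topol. 4 (2004), 1211--1251.

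\bibitem[J2]{J2} M. Jacobsson, \emph{Khovanov's conjecture over $\Z[c]$},
arXiv:math/0308151.

\bibitem[K1]{K1} M. Khovanov, \emph{A categorification of the Jones
polynomial}, Duke Math. J. 101 (2000), 359--426.

\bibitem[K2]{K2} M. Khovanov, \emph{An invariant of tangle cobordisms},
Trans. Amer. Math. Soc. 358 (2006), 315--327.

\bibitem[KP]{KP} D. S. Kahn and S. B. Priddy, \emph{Applications of the
transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972),
981--987.

\bibitem[Li]{Li} Y. L. Liu, \emph{Braiding on complex oriented Soergel
bimodules}, preprint, 2024.

\bibitem[LLS]{LLS} T. Lawson, R. Lipshitz and S. Sarkar, \emph{Homotopy
functoriality for Khovanov spectra}, J. Topol. 15 (2022); arXiv:2104.12907.

\bibitem[LMRSW]{LMRSW} Y. L. Liu, A. Mazel-Gee, D. Reutter, C. Stroppel and
P. Wedrich, \emph{A braided monoidal $(\infty,2)$-category of Soergel
bimodules}, preprint, 2024.

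\bibitem[LS1]{LS1} R. Lipshitz and S. Sarkar, \emph{A Khovanov stable
homotopy type}, J. Amer. Math. Soc. 27 (2014), 983--1042.

\bibitem[LS2]{LS2} R. Lipshitz and S. Sarkar, \emph{Spatial refinements and
Khovanov homology}, Proceedings of the International Congress of
Mathematicians, Rio de Janeiro, 2018; arXiv:1709.03602.

\bibitem[Mo]{Mo} J. M. Montesinos, \emph{On twins in the four-sphere I},
Quart. J. Math. Oxford 34 (1983), 171--199.

\bibitem[MW]{MW} J. Migdail and S. Wehrli, \emph{Functoriality of odd and
generalized Khovanov homology in $\R^3\times I$}, preprint, 2024.

\bibitem[MWW]{MWW} S. Morrison, K. Walker and P. Wedrich, \emph{Invariants
of $4$-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26
(2022), 3367--3420.

\end{thebibliography}

\end{document}
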